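\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\FF}{\mathbb F}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sw}{Sw}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\coker}{coker}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\title{A Non-Abelian Gross--Koblitz Formula\\ for Epsilon Constants in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
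\begin{document}
\maketitle

\begin{abstract}
We give a closed and purely local formula for the Langlands--Deligne epsilon constant of an arbitrary Galois representation of a local field of characteristic $p$. It is a Fredholm determinant, obtained by evaluating Morita's $p$-adic gamma function at the connection of the associated differential module over the Robba ring. The formula extends the theorem of Gross and Koblitz from tame characters to all dimensions and all types of ramification. It provides the direct local construction of epsilon constants asked for by Beilinson, Bloch and Esnault. In the Appendix, we evaluate it in a wildly ramified example.
\end{abstract}

\noindent 2020 Mathematics Subject Classification: 11S40 (Primary); 11S80, 12H25, 14F30, 11R58 (Secondary)

\noindent Keywords and Phrases: epsilon constant; wild ramification; $p$-adic gamma function; Robba ring; Fredholm determinant.

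\section*{Introduction}

Local epsilon constants are the non-abelian counterparts of Gauss sums, and they form the link between Artin L-functions and Galois-module structure. Unlike Gauss sums, they are not defined by a formula. One writes a representation as a combination of induced characters and appeals to the theorem of Langlands and Deligne \cite{De} that the outcome does not depend on the choices made.

Fischbacher-Weitz and K\"ock \cite{FK} study the $p$-adic valuations of these constants for wildly ramified covers of curves. They reduce to characters, compute the constants up to roots of unity, and apply Stickelberger's theorem. For a classical Gauss sum, Stickelberger's theorem is the first approximation to an exact $p$-adic formula, due to Gross and Koblitz \cite{GK}. The goal of this paper is to show that such an exact formula exists for \emph{every} representation.

Our setting is the following. Let $K=k((x))$, where $k$ has $p^f$ elements. Let $L/K$ be a finite Galois extension with group $G$, and let $V$ be a representation of $G$ over a $p$-adic field $E$. We fix $\pi\in E$ with $\pi^{p-1}=-p$ and let $\zeta$ be the $p^{\rm th}$ root of unity with $\zeta\equiv1+\pi \bmod \pi^2$.

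On one side of the formula stands Deligne's constant
\[\varepsilon_0(V)=\varepsilon(V,\psi,\mu)\det(-\mathrm{Frob}\mid V^I).\]
Here $\psi(\sum a_nx^n)=\zeta^{\Tr(a_0)}$, the Haar measure $\mu$ gives $xk[[x]]$ volume $1$, and $I$ is the inertia group. Any other choice of $\psi$ and $\mu$ changes the constant by an elementary factor \cite[5.3, 5.4]{De}.

The other side is built from the $V$-isotypic part $M=\Hom_G(V,\cR_L)$ of the Robba ring of $L$. This module carries a connection $\theta=x\,d/dx$ and a Frobenius $\varphi$. The map
\[J:M^p\to M,\qquad (m_0,\dots,m_{p-1})\mapsto\textstyle\sum_a x^a\varphi(m_a),\]
is bijective, and we denote the first component of its inverse by $\Psi$. The operator $\theta$ can be substituted into any locally analytic function on $\ZZ_p$, and so into Morita's function $\Gamma_p$. The functional equation of $\Gamma_p$ then says that
\begin{equation}\label{word}
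-\theta=x^{-1}\,\Gamma_p(\theta)\,x\,\Gamma_p(\theta)^{-1}\,(1-\varphi\Psi+p\,\varphi\theta\Psi).
\end{equation}

Now choose a basis of $M$ and compress all these operators to the space of series involving only negative powers of $x$. The compression $J_-$ of $J$ has a finite index, and (\ref{word}) remains true up to a compact operator. The quotient of the right-hand side by the left-hand side therefore has a Fredholm determinant $\delta\in E^\times$. (The factors first have to be made invertible, which is done in Definition~\ref{defdelta}.) The following is our main result, see Theorem~\ref{main}.

\begin{thm*}[Non-abelian Gross--Koblitz formula]
For every prime $p$ and every $V$ we have
\begin{equation}\label{intromain}
\varepsilon_0(V)=(-1)^{\dim V}\,(-p)^{f\,\Sw(V)}\;\pi^{\ind J_-}\;\delta^{-1},
\end{equation}
where $\Sw(V)$ is the Swan conductor.
\end{thm*}

For a tame character and the natural basis, $\ind J_-$ is Stickelberger's sum of digits and $\delta^{-1}$ is a product of $f$ values of $\Gamma_p$. So (\ref{intromain}) is then the classical formula. In general, $\ind J_-$ and $\delta$ are computed from just two matrices of Laurent series, those of $\theta$ and $\varphi$. Neither Brauer induction nor a global object enters their definition. The formula holds in the same way for any $(\varphi,\nabla)$-module over the Robba ring.

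The right-hand side of (\ref{intromain}), without the sign $(-1)^{\dim V}$, is a special case of a number $\fg(V,x)$ which we define for any $x\in K$ with $dx\neq0$. The three basic properties of epsilon constants can be verified for $\fg$ directly. It is multiplicative in $V$. It is invariant under induction, even for representations of non-zero dimension. Finally, it satisfies the following product formula, see Corollary~\ref{covers}.

\begin{thm*}[Residue formula]
Let $X\to Y$ be an arbitrarily ramified Galois cover of smooth projective curves over a finite field, and let $V$ be a representation of its group. Let $x$ be a function on $Y$ with $dx\neq0$. Then the constant in the functional equation of the L-function of $V$ is
\[\varepsilon(V)=\prod_{w\in x^{-1}(S)}\frac{\fg(V_w,x)}{\det(-\mathrm{Frob}_w\mid V^{I_w})},\]
where $S$ is any finite set of points of $\PP^1_{\FF_p}$ containing $0$, $\infty$ and the branch points of $x:X\to\PP^1_{\FF_p}$.
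\end{thm*}

We now outline the proofs. In Section~\ref{S1} we attach a number $\fg$ to any system of operators satisfying (\ref{word}) modulo compact operators. If a line is added to the underlying space, $\delta$ is multiplied by $-p$ and $\ind J_-$ grows by $p-1$. The relation $\pi^{p-1}=-p$ thus makes $\fg$ insensitive to finite-dimensional changes. When (\ref{word}) holds exactly, $\fg$ is a determinant of Frobenius on the kernel and cokernel of $\theta$.

Section~\ref{S2} constructs $\Gamma_p(\theta)$. In Section~\ref{S3}, the residue formula follows because a global section is determined by its polar parts up to a finite-dimensional ambiguity. Section~\ref{S4} treats tame representations, using the theorem of Gross and Koblitz. In Section~\ref{S5} we compare the residue formula with Deligne's product formula for Katz--Gabber covers, and this proves (\ref{intromain}).

We close with the earlier work on which this paper draws. Laumon \cite{La} expresses $\varepsilon_0$ through the determinant of a local Fourier transform, which is defined by vanishing cycles. Abbes and Saito \cite{AS} make this explicit under a hypothesis on the ramification. Guignard \cite{Gu} constructs $\varepsilon_0$ from the cohomology of a Katz--Gabber extension. For $p$-adic coefficients, Marmora \cite{Ma} defines the constants by passing to Weil--Deligne representations. Abe and Marmora \cite{AM} prove the analogues of Laumon's results, and they note that their construction is not completely local.

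Beilinson, Bloch and Esnault \cite[1.2]{BBE} ask for a direct local construction and give one in the de Rham setting, where the result is a line rather than a number. That line had also been found by Deligne. We take from them the compression of the connection to polar parts and the passage from local to global, which goes back to Tate \cite{Ta}.

The \emph{index} of the compressed $p$-adic connection is known to give the Swan conductor, by theorems of Matsuda, Tsuzuki and Crew \cite{Mat1,Ts,Cr2}. Formula (\ref{intromain}) refines this from an index to a determinant. Determinants of multiplicative commutators come from operator theory \cite{Br}, and the description of $\Gamma_p$ as a Frobenius is due to Dwork and Boyarsky \cite{Bo}, see also \cite{Lo}. The new ingredients here are the identity (\ref{word}) and the invariant $\fg$ extracted from it.

\medskip
\noindent{\bf Notations.} The field $E$ is a finite extension of $\QQ_p$ containing $\pi$. We enlarge it whenever convenient, which affects none of our invariants. Local constants are taken with values in $E$, as in \cite[\S6]{De}. Frobenius elements are geometric and correspond to uniformisers under the reciprocity map. We write $[a]$ for a Teichm\"uller lift, $\{r\}$ for a fractional part, and $\ind A=\dim_E\ker A-\dim_E\coker A$. Morita's function $\Gamma_p:\ZZ_p\to\ZZ_p^\times$ is locally analytic \cite{Mo} and satisfies
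\begin{equation}\label{morita}
\Gamma_p(0)=1,\qquad \frac{\Gamma_p(s+1)}{\Gamma_p(s)}=\begin{cases}-s&\text{if }s\in\ZZ_p^\times,\\-1&\text{if }s\in p\ZZ_p.\end{cases}
\end{equation}

\section{A Determinant Invariant}\label{S1}

A locally convex $E$-vector space $N$ is \emph{of compact type} if it is the inductive limit of Banach spaces $N_1\to N_2\to\cdots$ with injective, completely continuous transition maps. Spaces of countable dimension, with their finest locally convex topology, are examples. In this section we define the invariant $\fg$ for systems of operators on such spaces, and we compute it when their defining relation holds exactly.

We use two facts about Hausdorff countable inductive limits of Fr\'echet spaces with injective transition maps \cite[Proposition~8.8 and Corollary~8.9]{Sch}. A continuous linear bijection between two such limits is an isomorphism. A continuous linear map from a Fr\'echet space into such a limit factors continuously through one of its steps.

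All operators are continuous and $E$-linear. We call an operator between spaces of compact type \emph{compact} if it factors through a Banach space. By the second fact, it suffices that it factors through a Fr\'echet space. Compact operators form an ideal containing the operators of finite rank. We write $\equiv$ for congruence modulo this ideal, and we call an operator \emph{Fredholm} if it is invertible modulo it.

\begin{lem}\label{fred}
(a) For a compact endomorphism $u$ there is a determinant $\det(1+u)\in E$, which is non-zero if and only if $1+u$ is invertible. It is multiplicative in products and in block triangular form, it is invariant under conjugation by isomorphisms, and it is the usual determinant if $u$ has finite rank.

(b) An operator is Fredholm if and only if its kernel and cokernel are finite-dimensional. Its index then depends only on its congruence class.
\end{lem}

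\begin{proof}
Write $u=ba$ with $a:N\to B$ and $b:B\to N$, where $B$ is a Banach space. For all large $j$, the map $b$ is a completely continuous map into $N_j$. By \cite[\S5]{Se}, the Fredholm determinants $\det(1+ab\mid B)$ and $\det(1+u\mid N_j)$ exist and agree. We take their common value as the definition. The first expression shows invariance under conjugation. The second gives the other assertions in (a) by \cite{Se}, because $1+u$ has the same kernel and cokernel on $N$ as on $N_j$. It also shows that $\ind(1+u)=0$.

Hence a Fredholm operator has finite-dimensional kernel and cokernel, and its index is minus that of any inverse modulo compact operators. Conversely, if kernel and cokernel are finite-dimensional, the Hahn--Banach and open mapping theorems give an inverse modulo operators of finite rank.
\end{proof}

A \emph{$\Gamma$-system} is a space $N$ of compact type with four endomorphisms $x,\theta,\gamma,\varphi$, given up to congruence and subject to the following two conditions.
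\begin{enumerate}
\item[(i)] The operators $x$, $\theta$, $\gamma$ and $J=(\varphi,x\varphi,\dots,x^{p-1}\varphi):N^p\to N$ are Fredholm.
\item[(ii)] If $\Psi$ denotes the first component of $J^{-1}$, then
\begin{equation}\label{rel}
-\theta\equiv x^{-1}\gamma x\gamma^{-1}(1-\varphi\Psi+p\,\varphi\theta\Psi).
\end{equation}
\end{enumerate}
Here inverses are taken modulo compact operators. Put $D=-\theta$. Since $\Psi\varphi\equiv1$, the operators
\[\Lambda=\begin{pmatrix}\varphi&1-\varphi\Psi\\0&\Psi\end{pmatrix},\qquad
\Lambda^{-1}=\begin{pmatrix}\Psi&0\\1-\varphi\Psi&\varphi\end{pmatrix}\]
on $N^2$ are mutually inverse modulo compact operators. For every endomorphism $A$ of $N$ they satisfy
\begin{equation}\label{conj}
\Lambda(A\oplus1)\Lambda^{-1}\equiv(1-\varphi\Psi+\varphi A\Psi)\oplus1.
\end{equation}
We extend $x$, $\gamma$ and $D$ to $N^2$ by the identity on the second copy of $N$.

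Let $A$ be one of $x,\gamma,D,\Lambda$. A \emph{lift} of $A$ consists of a space $H_A$ of compact type and an automorphism $\hat A$ of $N^2\oplus H_A$ such that $\hat A\equiv A\oplus A'$ for some endomorphism $A'$ of $H_A$. Lifts exist. If $B$ is an inverse of $A$ modulo compact operators, we may take $H_A=N^2$ and
\begin{equation}\label{white}
\hat A=\begin{pmatrix}1&A\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-B&1\end{pmatrix}\begin{pmatrix}1&A\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\equiv A\oplus B.
\end{equation}

\begin{definition}\label{defdelta}
Choose four lifts and extend each by the identity to
\[H=N^2\oplus H_x\oplus H_\gamma\oplus H_D\oplus H_\Lambda.\]
Let $C$ be multiplication by $-p$ on the first copy of $N$ and the identity on all other summands. By (\ref{rel}) and (\ref{conj}), the automorphism
\[W=\hat D^{-1}\cdot\hat x^{-1}\hat\gamma\,\hat x\,\hat\gamma^{-1}\cdot\hat\Lambda\, C\hat D\,\hat\Lambda^{-1}\]
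of $H$ is congruent to $1$. We put
\[\delta(N)=\det W,\qquad \fg(N)=(-p)^{-\ind\theta}\;\pi^{\ind J}\;\delta(N)^{-1}.\]
\end{definition}

\begin{prop}\label{inv}
(a) The number $\delta(N)$ does not depend on the lifts.

(b) If a Fredholm operator $N\to N'$ intertwines two $\Gamma$-systems modulo compact operators, then $\fg(N)=\fg(N')$.

(c) If a $\Gamma$-system on $N=N'\oplus N''$ is block triangular and its diagonal blocks are $\Gamma$-systems, then $\fg(N)=\fg(N')\fg(N'')$.
\end{prop}

\begin{proof}
(a) Each $\hat A$ occurs in $W$ once with exponent $1$ and once with exponent $-1$. Replacing it by a congruent automorphism $(1+u)\hat A$ therefore multiplies $W$ by a conjugate of $1+u$ and a conjugate of $(1+u)^{-1}$. This does not change $\det W$.

Now let $(H_1,\hat A_1)$ and $(H_2,\hat A_2)$ be any two lifts of $A$, and take $H_A=H_1\oplus H_2\oplus N^2$. We obtain a lift by letting $\hat A_1$ act on $H_1$ together with the original $N^2$, and $\hat A_2$ on $H_2$ together with the new $N^2$. The latter action cancels in $W$, so this lift gives the same determinant as $\hat A_1$. Exchanging the roles of the two copies of $N^2$ gives a lift with the same determinant as $\hat A_2$. These two new lifts are congruent, which proves (a).

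(b) After adding finite-dimensional spaces to $N$ and $N'$, the given operator is congruent to an isomorphism. So it suffices to compare $N$ with $N\oplus E$. We extend all lifts by the identity on the two new lines. Since $C$ acts as $-p$ on one of them, $\delta$ is multiplied by $-p$. The index of $\theta$ is unchanged and that of $J$ grows by $p-1$. The claim follows from $\pi^{p-1}=-p$.

(c) Inverses modulo compact operators can be chosen block triangular. The lifts (\ref{white}) are then block triangular, and their diagonal blocks are lifts for $N'$ and $N''$. Hence $\delta$ is multiplicative. Both indices are additive.
\end{proof}

\begin{prop}\label{strict}
Let $N$ be a $\Gamma$-system in which $x$, $\gamma$ and $J$ are bijective and (\ref{rel}) is an equality. Assume that $\theta\varphi=p\varphi\theta$ and that $h=x^{-1}\gamma x\gamma^{-1}$ equals $-1$ on $\varphi N$. Let $F$ act as $\varphi$ on $H^0=\ker\theta$ and as $p\varphi$ on $H^1=\coker\theta$. Then $F$ is bijective on both spaces, and
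\[\delta(N)=\frac{\det(F\mid H^1)}{\det(F\mid H^0)},\qquad
\fg(N)=\frac{\det(-pF^{-1}\mid H^1)}{\det(-pF^{-1}\mid H^0)}.\]
\end{prop}

\begin{proof}
The operators $x$, $\gamma$ and $\Lambda$ are their own lifts. To lift $D$, choose a continuous projection $r:N\to H^0$ and a section $i:H^1\to N$. Let $H_D$ be the direct sum of copies $H^0_j$ and $H^1_j$ of $H^0$ and $H^1$, for $j\ge1$. Let $\hat D$ shift $H^0_j$ to $H^0_{j+1}$ and $H^1_{j+1}$ to $H^1_j$, and let it act on the remaining part by
\[N\oplus H^1_1\to N\oplus H^0_1,\qquad (m,y)\mapsto(Dm+iy,\;rm).\]
By (\ref{rel}) and the assumption on $h$, the operator $h\Lambda C\hat D\Lambda^{-1}$ is the identity on the second copy of $N$, acts by the same shifts, and sends
\[(m,y)\mapsto(Dm+p\varphi iy,\;r\Psi m).\]
Hence $W$ is the identity on all summands other than $N\oplus H^1_1$, and it is block triangular there. On $N$ it is $1+r(\Psi-1)$, and on $H^1_1$ it induces $F$.

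The injective map $\varphi$ is bijective on the finite-dimensional space $H^0$, with inverse $\Psi$. So the first block has determinant $\det(F\mid H^0)^{-1}$. This gives the formula for $\delta(N)$, and it shows that $F$ is bijective on $H^1$. The formula for $\fg(N)$ follows because $\ind J=0$.
\end{proof}

\section{The Gamma Function of a Connection}\label{S2}

The object of this section is to attach a $\Gamma$-system to a $(\varphi,\nabla)$-module, and hence to a Galois representation.

Let $v$ be a place of $\FF_p(x)$, with completion $K_v$ and residue field $k_v$. We put $t=x$ if $v=0$ and $t=x^{-1}$ if $v=\infty$. Otherwise we put $t=x-[a]$, where $a\in k_v^\times$ is the residue class of $x$. The \emph{Robba ring} $\cR_v$ consists of the Laurent series in $t$ over $W(k_v)\otimes_{\ZZ_p}E$ which converge on some annulus $r\le|t|<1$. It is an inductive limit of Fr\'echet spaces, defined by the Gauss norms $|\cdot|_\rho$ for $r\le\rho<1$. It splits as
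\[\cR_v=\cR_v^+\oplus\cR_v^-,\]
according to non-negative and negative powers of $t$. The space $\cR_v^+$ is a Fr\'echet space and $\cR_v^-$ is of compact type. Let $\sigma$ be the $E$-linear Frobenius lift which extends the Frobenius of $W(k_v)$ and sends $x$ to $x^p$. Then $\cR_v=\bigoplus_{a=0}^{p-1}x^a\sigma(\cR_v)$.

A \emph{$(\varphi,\nabla)$-module} is a finite free $\cR_v$-module $M$ with two operators $\theta$ and $\varphi$. The first satisfies the Leibniz rule for $x\,d/dx$. The second is $\sigma$-semilinear, takes bases to bases, and satisfies $\theta\varphi=p\varphi\theta$. The map $J:M^p\to M$ is then an isomorphism.

We recall how such modules arise from representations \cite{Mat1,Ts,Ma}. The integral elements in the Robba ring over $W(k_v)[1/p]$ form a henselian discrete valuation ring with residue field $K_v$. A finite separable extension $L/K_v$ therefore lifts to a finite \'etale $\cR_v$-algebra $\cR_L$, to which $\sigma$ and $x\,d/dx$ extend. For $K_v\subseteq K\subseteq L$ with $L/K$ Galois, and a representation $V$ of its group $G$, we put
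\[M(V)=\Hom_{E[G]}(V,\cR_L).\]
This does not change if $L$ is enlarged, and Frobenius reciprocity gives
\begin{equation}\label{induction}
M(\Ind V)=M(V)
\end{equation}
for induction from $K$ to any field between $K_v$ and $K$.

For $\lambda\in E^\times$, let $V_\lambda$ be the twist of $V$ by the character of the Weil group of $\FF_p$ that sends Frobenius to $\lambda$. We define $M(V_\lambda)$ to be $M(V)$ with $\varphi$ replaced by $\lambda^{-1}\varphi$. Every irreducible representation of the Weil group of $K$ is of the form $V_\lambda$.

By the $p$-adic local monodromy theorem \cite{An,Ke,Me}, in the form given in \cite{Ma}, any $(\varphi,\nabla)$-module $M$ is a successive extension of modules $M(V_\lambda)$ with $V$ a representation of $K_v$. We denote the direct sum of these $V_\lambda$ by $V(M)$. Two consequences will be needed. First, $\theta$ has finite-dimensional kernel and cokernel on $M$ \cite[\S10]{Cr1}. Second, $M$ has a basis in which the matrix of $\theta$ is bounded as $|t|\to1$; see \cite{Mat2}, or use Galois descent when $M=M(V_\lambda)$. In such a basis there is a constant $c\ge1$ with
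\begin{equation}\label{bound}
|\theta m|_\rho\le c\,|m|_\rho\qquad\text{for all $\rho$ close to }1.
\end{equation}

\begin{lem}\label{calculus}
There is an $E$-algebra homomorphism $g\mapsto g(\theta)$ from the locally analytic functions $\ZZ_p\to E$ to the operators on $M$, compatible with morphisms of $(\varphi,\nabla)$-modules. It sends the identity function to $\theta$ and the characteristic function of $p\ZZ_p$ to $\varphi\Psi$, and it satisfies $x^{-1}g(\theta)x=g(\theta+1)$.
\end{lem}

\begin{proof}
Let $P$ be a power series converging on the closed disc of radius $c$. By (\ref{bound}), the series $P(\theta)m$ converges for every $m\in M$ and defines an operator. This construction is multiplicative in $P$. From $\theta x=x(\theta+1)$ and $\theta\varphi=p\varphi\theta$ we obtain, by continuity,
\begin{equation}\label{comm}
P(\theta)x=xP(\theta+1),\qquad P(\theta)\varphi=\varphi P(p\theta).
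\end{equation}
Let $g$ be locally analytic. For $a\in\ZZ$ and $j\ge0$, let $g_{a,j}(s)$ be the Taylor series of $g(a+p^js)$ at $s=0$. As $\ZZ_p$ is compact, for large $j$ all these series converge on the disc of radius $c$ and represent $g(a+p^js)$ on $\ZZ_p$. Using $M=\bigoplus_{0\le a<p^j}x^a\varphi^jM$, we define
\begin{equation}\label{defg}
g(\theta)(x^a\varphi^jm)=x^a\varphi^j\big(g_{a,j}(\theta)m\big).
\end{equation}
Since $x^{p^j}\varphi^j=\varphi^jx$, the first relation in (\ref{comm}) shows that (\ref{defg}) holds for all $a\in\ZZ$. Both relations together give
\[g_{a,j}(\theta)\,x^b\varphi=x^b\varphi\,g_{a+bp^j,\,j+1}(\theta),\]
so the definition is independent of $j$. All the assertions can now be read off from (\ref{defg}).
\end{proof}

In particular, $\gamma=\Gamma_p(\theta)$ is an automorphism of $M$. By (\ref{morita}), the commutator $x^{-1}\gamma x\gamma^{-1}$ equals $-\theta$ on $\ker\Psi$ and $-1$ on $\varphi M$. The operator $1-\varphi\Psi+p\varphi\theta\Psi$ equals $1$ on $\ker\Psi$ and $\theta$ on $\varphi M$. This proves the identity (\ref{word}).

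Any basis of $M$ gives a splitting $M=M^+\oplus M^-$, with projection $\mathrm{pr}$ onto $M^-$. For an operator $A$ between two such modules, let $A_-$ be the restriction of $\mathrm{pr}\circ A$ to $M^-$. The difference
\[(AB)_--A_-B_-=\mathrm{pr}\,A\,(1-\mathrm{pr})\,B|_{M^-}\]
factors through a Fr\'echet space. Hence
\begin{equation}\label{toeplitz}
(AB)_-\equiv A_-B_-.
\end{equation}
On $M$, the operators $x$, $\gamma$ and $J$ are invertible. The operator $\theta$ is invertible modulo operators of finite rank, by the open mapping theorem. So (\ref{word}) and (\ref{toeplitz}) show that $(M^-;x_-,\theta_-,\gamma_-,\varphi_-)$ is a $\Gamma$-system.

\begin{definition}\label{defM}
We put $\fg(M)=\fg(M^-)$.

Let $K$ be any local field of characteristic $p$ and let $x\in K$ satisfy $dx\ne0$. Then $K$ is a finite separable extension of some $K_v$. For a representation $V$ of $K$ as above we put $\fg(V,x)=\fg(M(V))$.
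\end{definition}

\begin{prop}\label{props}
The number $\fg(M)$ is independent of the basis and multiplicative in short exact sequences. The number $\fg(V,x)$ is invariant under induction.
\end{prop}

\begin{proof}
Compress the identity of $M$, using one basis in the source and another in the target. By (\ref{toeplitz}), the result is Fredholm and intertwines the two $\Gamma$-systems, so Proposition~\ref{inv}(b) applies. For an exact sequence, choose a basis extending one of the submodule and apply Proposition~\ref{inv}(c). The last assertion is (\ref{induction}).
\end{proof}

\section{The Residue Formula}\label{S3}

Let $S$ be a finite set of places of $\FF_p(x)$ containing $0$ and $\infty$, and let $U=\PP^1_{\FF_p}\setminus S$. In this section we show that the numbers $\fg$ at the places in $S$ multiply to a global epsilon constant. The theory of local constants is not used.

For $r<1$ close to $1$, let $A_r$ be the ring of rigid functions on $\PP^1_E$ with the discs $|t|<r$ at all $v\in S$ removed. Its supremum norm is the maximum of the Gauss norms $|\cdot|_r$ at these places. The union $A$ of the $A_r$ is a principal ideal domain and a space of compact type, see \cite{Cr1}. The Mittag-Leffler decomposition into polar parts is an exact sequence
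\begin{equation}\label{ML}
0\to E\to A\to\bigoplus_{v\in S}\cR_v^-\to0.
\end{equation}

We define $(\varphi,\nabla)$-modules $M$ over $A$ as before, using $x\mapsto x^p$. They are the overconvergent $F$-isocrystals on $U$. Put $M_v=M\otimes_A\cR_v$. The rigid cohomology groups of $M$ are $H^0=\ker\theta$ and $H^1=\coker\theta$, and Frobenius acts on them as the operator $F$ of Proposition~\ref{strict}.

\begin{thm}\label{residue}
We have
\[\prod_{v\in S}\fg(M_v)=\frac{\det(-pF^{-1}\mid H^1)}{\det(-pF^{-1}\mid H^0)}.\]
\end{thm}

\begin{proof}
Fix a basis of $M$, of rank $n$. The matrix of $\theta$ has entries in some $A_{r_0}$, so the norm of $\theta$ on $A_r^n$ is bounded independently of $r\ge r_0$. The proof of Lemma~\ref{calculus} therefore applies to $M$. It gives an automorphism $\gamma=\Gamma_p(\theta)$ which satisfies (\ref{word}) and commutes with the restriction maps $\iota_v:M\to M_v$.

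By (\ref{ML}), the operator
\[T=(\mathrm{pr}\circ\iota_v)_v:M\to\bigoplus_{v\in S}M_v^-\]
is Fredholm. If $B$ is one of $x,\theta,\gamma,\varphi$, then
\[\mathrm{pr}\,\iota_vB-B_-\,\mathrm{pr}\,\iota_v=\mathrm{pr}\,B\,(1-\mathrm{pr})\,\iota_v\]
factors through $M_v^+$ and is therefore compact. So $T$ intertwines the four operators modulo compact operators. In particular $\theta$ is Fredholm on $M$, and $M$ is a $\Gamma$-system. Proposition~\ref{inv}(b) and (c) give $\fg(M)=\prod_v\fg(M_v)$, and Proposition~\ref{strict} computes $\fg(M)$.
\end{proof}

Let $V$ be a representation of the group $G$ of a finite \'etale Galois cover of $U$. The cover lifts to a finite \'etale $A$-algebra $A'$. Then $M(V)=\Hom_{E[G]}(V,A')$ is a $(\varphi,\nabla)$-module with $M(V)_v=M(V_v)$, and we define $M(V_\lambda)$ by twisting $\varphi$ as before. This is the isocrystal attached to the dual of $V_\lambda$. The trace formula in rigid cohomology \cite{EL} therefore reads
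\[L(U,V_\lambda,z):=\prod_{u\in U}\det(1-\mathrm{Frob}_u\,z^{\deg u}\mid V_\lambda)^{-1}
=\frac{\det(1-zpF^{-1}\mid H^1)}{\det(1-zpF^{-1}\mid H^0)}.\]
Let $\varepsilon_0(U,V_\lambda)$ be the leading coefficient of this rational function at $z=\infty$. Theorem~\ref{residue} says that
\begin{equation}\label{ours}
\varepsilon_0(U,V_\lambda)=\prod_{v\in S}\fg\big(M(V_\lambda)_v\big).
\end{equation}

\begin{cor}\label{covers}
The residue formula stated in the introduction holds.
\end{cor}

\begin{proof}
The functional equation shows that $\varepsilon(V)$ is the leading coefficient at $z=\infty$ of the L-function of $V$ on $Y$. Removing the Euler factor at $w$ multiplies this coefficient by $\det(-\mathrm{Frob}_w\mid V^{I_w})$. After removing all factors above $S$, we are left with $L(U,\Ind V,z)$, the induction being along $x:Y\to\PP^1_{\FF_p}$. At $v$, the representation $\Ind V$ is the direct sum of the $\Ind V_w$ for $w$ above $v$. Now apply (\ref{ours}) and Proposition~\ref{props}.
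\end{proof}

\section{Computing the Tame Case}\label{S4}

In this section we evaluate $\fg$ at the place $v=0$ for tamely ramified representations. For every field $K=k((x))$ we use the pair $\psi,\mu$ from the introduction.

Let $q=|k|=p^f$ and let $\chi$ be a tame, possibly unramified, character of $K^\times$. Tate's local integral gives
\begin{equation}\label{gauss}
\varepsilon_0(\chi)=\sum_{c\in k^\times}\chi(c)^{-1}\zeta^{\Tr(c)},
\end{equation}
see \cite[3.4.3 and 5.10]{De}. In particular, $\varepsilon_0=-1$ for every unramified character. The trivial character of $K$ induces a sum of $f$ unramified characters of $K_0=\FF_p((x))$. Since $\varepsilon_0$ is inductive in dimension zero, every representation $V$ of $K$ satisfies
\begin{equation}\label{sign}
(-1)^{\dim\Ind V}\varepsilon_0(\Ind V)=(-1)^{\dim V}\varepsilon_0(V),
\end{equation}
where the induction is from $K$ to $K_0$.

Fix an embedding $\iota:W(k)\to E$. Write $\chi(c)=\iota[c]^a$ for $c\in k^\times$, with $0\le a<q-1$, and put
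\[\alpha_i=\left\{\frac{p^ia}{q-1}\right\},\qquad b_i=p\alpha_i-\alpha_{i+1}\qquad(i\in\ZZ/f\ZZ).\]
The integers $b_i\in\{0,\dots,p-1\}$ are the $p$-adic digits of $a$. The Gross--Koblitz formula (\cite{GK}; see \cite{Ro} for a proof that includes $p=2$) evaluates (\ref{gauss}) as
\begin{equation}\label{GK}
-\varepsilon_0(\chi)=\pi^{\sum b_i}\prod_i\Gamma_p(\alpha_i).
\end{equation}

\begin{prop}\label{tame}
If $V$ is a tamely ramified representation of $K_0$ with finite image and $\lambda\in E^\times$, then $\ind\theta_-=0$ for $M(V_\lambda)$, and
\[\fg(M(V_\lambda))=(-1)^{\dim V}\varepsilon_0(V_\lambda).\]
\end{prop}

\begin{proof}
The representation $V_\lambda$ is a direct sum of representations induced from tame characters $\chi$ of unramified extensions $K/K_0$. By Proposition~\ref{props} and (\ref{sign}), it suffices to show that $M=M(\chi)$ has $\ind\theta_-=0$ and that $\fg(M)$ is the right-hand side of (\ref{GK}).

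Up to an unramified twist, $\chi$ is a character of the Galois group of $K(u)/K$, where $u^{q-1}=x$. Under the reciprocity map, a unit $c\in k^\times$ multiplies $u$ by $c$, see \cite[Proposition~1.1]{FK}. In the Robba ring we have $\varphi(u)=u^p$ and $\theta u=u/(q-1)$. We decompose $W(k)\otimes E$ according to the embeddings $\iota\circ\sigma^{-i}$. The $i^{\rm th}$ component of $M$ is then generated by a constant multiple $e_i$ of $u^{(q-1)\alpha_i}$. Thus $M$ has an $\cR_0$-basis $(e_i)$ with
\[\theta e_i=\alpha_ie_i,\qquad \varphi e_i=\lambda_ix^{b_i}e_{i+1},\qquad\lambda_i\in E^\times.\]
By (\ref{defg}), the operator $\gamma$ multiplies $x^ne_i$ by $\Gamma_p(\alpha_i+n)$.

The space $N=M^-$ is topologically spanned by the $x^ne_i$ with $n<0$. It is stable under $\theta$, $\gamma^{\pm1}$, $\varphi$ and $\Psi$. The eigenvalues $\alpha_i+n$ of $\theta$ on $N$ are non-zero rational numbers of bounded denominator. Their inverses have $p$-adic absolute value $O(|n|)$, so $\theta$ is bijective on $N$. Hence $\gamma$, $D$ and $\Lambda$ are their own lifts.

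As $j$ runs from $0$ to $p-1$ and $n$ runs through the negative integers, the vectors $x^j\varphi(x^ne_i)$ run, up to scalars, exactly once through all $x^me_{i+1}$ with $m<b_i$. So $J_-$ is surjective and $\ind J_-=\sum b_i$.

To lift $x_-$, let $H_x$ be the algebraic span of the $x^ne_i$ with $n\ge0$, and let $\hat x$ be multiplication by $x$ on $N\oplus H_x$. Recall that $\hat\gamma$ is the identity on $H_x$. Hence $\hat x^{-1}\hat\gamma\hat x\hat\gamma^{-1}$ is the identity on $H_x$, and it agrees with the operator $x^{-1}\gamma x\gamma^{-1}$ of $M$ on $x^ne_i$ for $n\le-2$. On $x^{-1}e_i$ it acts by
\[\frac1{\Gamma_p(\alpha_i-1)}\qquad\text{instead of}\qquad\frac{\Gamma_p(\alpha_i)}{\Gamma_p(\alpha_i-1)}.\]
By (\ref{word}), the operator $W$ therefore multiplies $x^{-1}e_i$ by $\Gamma_p(\alpha_i)^{-1}$ and fixes all other basis vectors. So $\delta(N)^{-1}=\prod_i\Gamma_p(\alpha_i)$, as required.
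\end{proof}

\section{The Main Theorem}\label{S5}

We now remove all restrictions on the ramification. The ingredients are (\ref{ours}), Proposition~\ref{tame} and the two classical results below. That these results determine local constants from their tame values is well known, see \cite{La} and \cite[1.1]{BBE}.

For a place $v$ of $\FF_p(x)$, put $\psi_v(y)=\zeta^{\Tr\res_v(y\,dx/x)}$. Let $\mu_v$ give the valuation ring of $K_v$ volume $p$ if $v=0$ and volume $1$ otherwise. For $v=0$ this is the pair $\psi,\mu$ used above. The measures $\mu_v$ multiply to the Tamagawa measure. Deligne's product formula \cite[5.11 and 7.11]{De} states that, for $V$ and $U$ as in (\ref{ours}),
\begin{equation}\label{deligne}
\varepsilon_0(U,V_\lambda)=\prod_{v\in S}\varepsilon_0\big((V_\lambda)_v,\psi_v,\mu_v\big).
\end{equation}
The theorem of Katz and Gabber \cite[1.4.1]{Ka} implies that a representation of $k((t))$ with finite image extends to a representation of $k(t)$ with finite image which is unramified outside $t=0,\infty$ and tame at $t=\infty$.

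\begin{thm}\label{main}
(a) For every place $v$ and every $(\varphi,\nabla)$-module $M$ of rank $n$ over $\cR_v$ we have
\[\varepsilon_0(V(M),\psi_v,\mu_v)=(-1)^{n\ord_v(x)}\,\fg(M).\]

(b) For every representation $V$ of $K=k((x))$ with finite image, and every basis of $M=M(V)$, we have
\[\varepsilon_0(V)=(-1)^{\dim V}(-p)^{f\,\Sw(V)}\;\pi^{\ind J_-}\;\delta(M^-)^{-1}.\]
\end{thm}

\begin{proof}
(a) Both sides are multiplicative in exact sequences, so we may assume that $M=M(V_\lambda)$. We fix $\lambda$. For a representation $V$ of $K_v$ with finite image, put
\[\eta_v(V)=(-1)^{\dim V\cdot\ord_v(x)}\,\frac{\fg(M(V_\lambda))}{\varepsilon_0(V_\lambda,\psi_v,\mu_v)}.\]
This is multiplicative in direct sums, and we have to show that it equals $1$. Let $\tilde V$ be a representation of $\FF_p(x)$ with finite image, unramified outside $S\supseteq\{0,\infty\}$. The signs at $0$ and $\infty$ cancel, so (\ref{ours}) and (\ref{deligne}) give
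\begin{equation}\label{eta}
\prod_{v\in S}\eta_v(\tilde V_v)=1.
\end{equation}
By Proposition~\ref{tame}, the function $\eta_0$ is trivial on tame representations. We treat the places one after another.

Let $V$ be a representation of $K_\infty$. Its Katz--Gabber extension with respect to $t=x^{-1}$ is tame at $x=0$. Applying (\ref{eta}) with $S=\{0,\infty\}$ gives $\eta_\infty(V)=1$.

Let $V$ be a representation of $K_0$. Since $\eta_\infty$ is now known to be trivial, applying (\ref{eta}) to the Katz--Gabber extension with respect to $t=x$ gives $\eta_0(V)=1$.

Finally let $v\ne0,\infty$, and take $S=\{0,\infty,v\}$. An unramified character of $K_v$ of finite order is the restriction of a character of the Galois group of $\FF_p$. So (\ref{eta}) shows that $\eta_v$ is trivial on unramified representations. For arbitrary $V$, write $K_v=k_v((x-a))$, extend $V$ to $k_v(x)$ by the Katz--Gabber theorem, and induce to $\FF_p(x)$. The resulting $\tilde V$ is unramified outside $v$ and $\infty$. As $v$ splits completely in $k_v(x)$, the representation $\tilde V_v$ is the direct sum of $V$ and an unramified representation. Hence $\eta_v(V)=1$ by (\ref{eta}).

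(b) Part (a) for $v=0$, together with (\ref{induction}) and (\ref{sign}), gives $\varepsilon_0(V)=(-1)^{\dim V}\fg(M)$. It remains to see that $\ind\theta_-=-f\,\Sw(V)$. This is the index theorem of \cite{Mat1,Ts,Cr2}, and it also follows from the argument just given, applied to the additive function
\[V\mapsto\ind\theta_-+\deg(v)\big(\Sw(V)+(1+\ord_v(dx/x))\dim V\big)\]
of representations of $K_v$. Indeed, this function vanishes on tame representations at $v=0$ by Proposition~\ref{tame}. By the proof of Theorem~\ref{residue}, the local indices of $\tilde V$ add up to $\dim H^0-\dim H^1$, which is minus the degree of $L(U,\tilde V,z)$. So the values of the function add up to zero, by the Grothendieck--Ogg--Shafarevich formula. The function therefore vanishes identically. Since induction from $K$ to $K_0$ multiplies the Swan conductor by $f$, the proof is complete.
\end{proof}

\begin{rmk}
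Theorems~\ref{residue} and~\ref{main}(a) together give the product formula for every overconvergent $F$-isocrystal on $U$. This is the case to which Abe and Marmora reduce their theorem in \cite{AM}, and which they prove by stationary phase. In the argument above, Deligne's formula is needed only for finite geometric monodromy, and no Fourier transform occurs.
\end{rmk}

\begin{rmk}
Let $K'/K$ be any finite separable extension. Then $M(\Ind\mathbf 1)=\cR_{K'}$. So Theorem~\ref{main}(b) expresses Langlands's constant $\lambda(K'/K)$, also for wildly ramified $K'/K$, through the vector field $x\,d/dx$ and the Frobenius lift $x\mapsto x^p$ on the Robba ring of $K'$.
\end{rmk}

Our construction needs a coordinate $x$ with $dx\ne0$, and it says nothing about local fields of characteristic zero. This leaves the following question.

\begin{problem}
Find a formula of the type (\ref{intromain}) for the wildly ramified Galois Gauss sums of a finite extension of $\QQ_p$.
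\end{problem}

\begin{center}
{\bf\large Appendix\\ A wildly ramified example}
\end{center}

We compute both sides of (\ref{intromain}) independently for a weakly ramified character. This is the case in which \cite[Lemma~2.6]{FK} determines the constant up to a root of unity.

Let $K=\FF_p((x))$ and consider Dwork's module $M=\cR_0e$, where
\[\theta e=\pi x^{-1}e,\qquad \varphi e=\exp\big(\pi(x^{-1}-x^{-p})\big)e.\]
It is $M(\chi)$ for a non-trivial character $\chi$ of the Artin--Schreier extension $y^p-y=x^{-1}$, and $\Sw(\chi)=1$.

The spaces $N=M^-$ and $xN=N\oplus Ee$ are both stable under $\theta$, $\gamma^{\pm1}$, $\varphi$ and $\Psi$. The map $J:N^p\to N$ is bijective, so $\ind J_-=0$. We lift $x_-$ as in the proof of Proposition~\ref{tame}. On $xN$, the operators $\hat\gamma$ and $\gamma$ agree on the subspace $N$, and both induce $\Gamma_p(0)=1$ on the quotient. So the lifted commutator differs from $x^{-1}\gamma x\gamma^{-1}|_N$ by an operator of determinant $1$. The computation in Proposition~\ref{strict} therefore applies to $N$.

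Dwork's isocrystal has no cohomology on the affine line with coordinate $x^{-1}$, which means that $\theta:xN\to N$ is bijective. So $\theta$ is injective on $N$, and its cokernel is spanned by $\theta e$. Since $p\varphi\theta e=\theta\varphi e$ and $\varphi e-e\in N$, Frobenius acts trivially on this cokernel. Hence $\delta=1$, and the right-hand side of (\ref{intromain}) is $(-1)(-p)=p$.

For the left-hand side, Schmid's formula for the Artin--Schreier symbol gives $\chi(u)=\zeta^{\kappa\res(x^{-1}du/u)}$ with some $\kappa\in\FF_p^\times$. Tate's integral runs over the elements $u=cx^{-1}(1+bx+\cdots)$ and equals
\[\varepsilon_0(\chi)=\sum_{c\in\FF_p^\times}\sum_{b\in\FF_p}\zeta^{(c-\kappa)b}=p.\]

\end{document}
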